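\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbf C}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\KK}{{\mathbf K}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\td}{td}

\title[Gushel--Mukai threefolds]{Gushel--Mukai threefolds and del Pezzo fibrations of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

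\begin{abstract}
No smooth Gushel--Mukai threefold is birationally solid, and a general one is birational to a del Pezzo fibration of degree two. We also show that the birational automorphism group of a del Pezzo fibration of degree two is never simple, and that Khashin's proposed factorization of birational maps between Gushel--Mukai threefolds fails.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless another field is named. The two results of this note are Theorems (\ref{main1}) and (\ref{main2}).

A Fano variety of Picard number one is {\it solid} if it is not birational to a Mori fibre space with a base of positive dimension. The notion goes back to Shokurov (\cite{Sh88}), and Abban and Okada (\cite{AO18}) proposed the classification of solid Fano threefolds; see \cite{GO25} for a survey. Smooth Fano threefolds of Picard number one form $17$ families, and for $16$ of them the answer for a general member is classical (\cite{IP99}). Those of anticanonical degree $2$ or $4$, and the general ones of degree $6$, are birationally rigid, hence solid. Thirteen families consist of varieties birational to conic bundles or del Pezzo fibrations. The last family is that of {\it Gushel--Mukai (GM) threefolds}, the smooth Fano threefolds $X$ with $\Pic X=\ZZ K_X$ and $(-K_X)^3=10$.

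\begin{question}\label{q1}
Is a GM threefold, or at least a general one, solid?
\end{question}

In the 1980s Khashin described five kinds of birational maps between GM threefolds. Two are the transformations attached to a line and to a conic. The other three are the involutions attached to a point, to a twisted cubic and to an elliptic quartic. He asserted, without proof, a positive answer to the next question (see \cite[Section 1]{DIM12}).

\begin{question}\label{q2}
Is every birational map between GM threefolds a composite of maps of these five kinds and isomorphisms?
\end{question}

The third question is the degree two case of a problem of Blanc and Yasinsky (\cite[Section 1]{BY20}), who settled degree three.

\begin{question}\label{q3}
Can the group of birational automorphisms of a del Pezzo fibration of degree $2$ be simple?
\end{question}

We answer all three questions in the negative.

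\begin{theorem}\label{main1}
Let $X$ be a GM threefold.
\begin{enumerate}
\item $X$ is not solid.
\item If $X$ is general, then $X$ is birational to a del Pezzo fibration of degree $2$ over $\PP^1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Let $X$ be a Mori fibre space birational to a del Pezzo fibration of degree $2$.
\begin{enumerate}
\item $\Bir(X)$ has a split surjection onto a free product of infinitely many groups of order $2$. In particular it is not simple.
\item For every $d$, some element of $\Bir(X)$ is not a composite of birational maps between Mori fibre spaces, each of which can be defined over a field of transcendence degree at most $d$ over $\QQ$. In particular $\Bir(X)$ is not generated by maps of bounded degree.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item A general member of one of the $17$ families is solid if and only if it is birationally rigid, if and only if $(-K)^3\le 6$.
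\item A general GM threefold has birational automorphisms which are not composites of Khashin's maps and isomorphisms.
\end{enumerate}
\end{corollary}

Part (1) is Theorem (\ref{main1})(1) combined with the classical cases. For (2), each of Khashin's maps is determined, up to an isomorphism of its target, by a GM threefold in $\PP^7$ and a point or a curve of degree at most $4$ on it. Such pairs are parametrized by a scheme of finite type over $\QQ$, so Theorems (\ref{main1})(2) and (\ref{main2})(2) apply.

Let us compare this with earlier work. A general GM threefold is irrational (\cite{Be77}), and irrationality of all ordinary ones is obtained in the recent preprint \cite{CCKKM26}. Debarre, Iliev and Manivel showed that a general GM threefold is birational to a two-dimensional family of GM threefolds, but not to a smooth quartic double solid (\cite{DIM12}). Fibre structures are known on nodal degenerations (\cite{DIM11}). To our knowledge none was known on a general smooth GM threefold.

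Theorem (\ref{main1}) is proved in Section 3. By Debarre and Kuznetsov (\cite{DK18}), GM threefolds with the same associated Lagrangian subspace are birational. We show that among them there is always one which carries a pencil of hyperplane sections with a common triple point. Such pencils are a classical source of del Pezzo fibrations in degree $18$, where they exist at a general point (\cite{Ta89}). In degree $10$ we have to choose both the model and the point.

Theorem (\ref{main2}) is proved in Section 4. The homomorphism is built from Bertini involutions by the method of Blanc, Lamy and Zimmermann (\cite{BLZ21}), following the plan of \cite{BY20}. There a link is measured by the genus of its centre. In degree two the centres are sections, so the genus carries no information. We use the transcendence degree of a field of definition instead.

\medskip
{\bf Notation.} Mori fibre spaces are projective, $\QQ$-factorial and terminal. A {\it del Pezzo fibration} is a three-dimensional Mori fibre space over a curve, and its degree is that of its generic fibre. The symbol $V_i$ denotes a vector space of dimension $i$. Given a basis $e_1,e_2,\dots$, we write $e_{ij}=e_i\wedge e_j$ and $e_{ijk}=e_i\wedge e_j\wedge e_k$, and $p_{ij}$ are the Pl\"ucker coordinates. The wedge product gives a symplectic form $\omega$ on $\wedge^3V_6$, and $\LG$ is its Lagrangian Grassmannian. A {\it decomposable vector} is a non-zero vector of the form $u\wedge v\wedge w$.

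\section{Preliminaries.}

We first recall how GM threefolds are described by linear algebra. Let $A\in\LG$ contain no decomposable vector. Let $V_5\subset V_6$ be a hyperplane and $v_0\in V_6\setminus V_5$. Put
$$W=\{w\in\wedge^2V_5 \mid \xi+v_0\wedge w\in A \text{ for some } \xi\in\wedge^3V_5\}.$$
This is the annihilator of $A\cap\wedge^3V_5$ under the wedge pairing into $\wedge^5V_5\simeq\CC$. The rule
\begin{equation}\label{eq:q}
q(w,w')=-\xi\wedge w' \qquad (\xi+v_0\wedge w\in A,\ w'\in W)
\end{equation}
defines a symmetric form on $W$. Write $Q(w)=q(w,w)$. If $\dim(A\cap\wedge^3V_5)=2$, set
$$X_{A,V_5}=\Gr(2,V_5)\cap\PP(W)\cap(Q=0).$$
If this dimension is $3$, define $X_{A,V_5}\subset\PP(W\oplus\CC)$ by the Pl\"ucker relations and by $Q+y^2=0$, where $y$ is the new coordinate. These two cases are called {\it ordinary} and {\it special}. The following theorem is due to Debarre and Kuznetsov, building on work of O'Grady and Iliev--Manivel; see \cite[Section 3 and Corollary 4.16]{DK18} and the survey \cite{De20}.

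\begin{theorem}\label{dk}
\begin{enumerate}
\item One has $\dim(A\cap\wedge^3V_5)\le3$ for all $V_5$. If $A$ is general, the value $3$ does not occur.
\item $X_{A,V_5}$ is an anticanonically embedded GM threefold. Every GM threefold has this form and determines $A$ up to $\GL(V_6)$.
\item If $\dim W=8$ and $\Gr(2,V_5)\cap\PP(W)\cap(Q=0)$ is a smooth threefold, then it is the GM threefold with Lagrangian
$$A=\{\xi+v_0\wedge w\mid \xi\in\wedge^3V_5,\ w\in W,\ \xi\wedge w'+q(w,w')=0 \text{ for all } w'\in W\}.$$
\item GM threefolds with the same Lagrangian are birational.
\end{enumerate}
\end{theorem}

A GM threefold will be called {\it general} if its Lagrangian lies in a suitable dense open subset of $\LG$.

Next we collect what we need from the Sarkisov program. A {\it rank $r$ fibration} in the sense of \cite[Section 3]{BLZ21} is a relative Mori dream space $T\to B$ over a klt base of smaller dimension, with $\rho(T/B)=r$ and $-K_T$ relatively big, such that $T$ and the output of every $D$-MMP from $T$ over $B$ are $\QQ$-factorial and terminal. It {\it dominates} $Y\to B'$ if it factors through a birational contraction $T\dashrightarrow Y$ and a morphism $B'\to B$ with connected fibres. Rank $1$ fibrations are Mori fibre spaces, and rank $2$ fibrations correspond to Sarkisov links. The links dominated by a rank $3$ fibration form a cycle $\chi_m\circ\dots\circ\chi_1=id$, called an {\it elementary relation}.

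\begin{theorem}\label{sarkisov}
In dimension three the following hold.
\begin{enumerate}
\item Over an algebraically closed field of characteristic zero, a birational map between Mori fibre spaces is a composite of Sarkisov links and isomorphisms. If the Mori fibre spaces and the map lie over a curve $B$, the links can be taken over $B$.
\item The relations between links are generated by the elementary relations and by the trivial ones, which express inversion of links and composition with isomorphisms.
\item A general fibre of a rank $r$ fibration is isomorphic in codimension one to a Fano variety with terminal singularities, not necessarily $\QQ$-factorial. In particular, if it is a surface, it is a del Pezzo surface.
\item Fano threefolds with terminal singularities form a bounded family.
\end{enumerate}
\end{theorem}

For (1) see \cite{Co95}, and also \cite{Li18} for the relative form. Statement (2) is proved in \cite[Section 4]{BLZ21}. Statement (3) is \cite[Corollary 3.6]{BLZ21}, after passing to the anticanonical model. Both are summarized in \cite[Section 2]{BY20}. Statement (4) is proved in \cite{KMMT00}.

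Finally, let $G$ be a del Pezzo surface of degree $2$ and Picard number one over a field $\KK$ of characteristic zero. Call $\tau\in G(\KK)$ {\it good} if the blow-up $\Sigma_\tau$ of $G$ at $\tau$ is a del Pezzo surface. Its degree is then one, and its Bertini involution acts on divisor classes by $D\mapsto 2(D.K)K-D$, where $K=K_{\Sigma_\tau}$. This involution exchanges the exceptional curve with another $(-1)$-curve. Thus $\Sigma_\tau$ has exactly two extremal contractions, both birational onto a copy of $G$, and it has no morphism onto a curve. Let $\beta_\tau\in\Bir(G)$ be the induced involution. The next fact is classical (Manin, Iskovskikh; see \cite{Is96}), and we include its short proof.

\begin{proposition}\label{free}
Let $\tau_1,\dots,\tau_r$ be good points, with $r\ge1$ and $\tau_j\ne\tau_{j+1}$ for all $j$. Then $\beta_{\tau_r}\circ\dots\circ\beta_{\tau_1}\notin\Aut(G)$.
\end{proposition}

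\begin{proof}
Consider a mobile subsystem of $|-nK_G|$ with multiplicity $m$ at $\tau$. For its transform by $\beta_\tau$, the corresponding numbers are $n'=3n-2m$ and $m'=4n-3m$. If $m<n$, then $m'>n'>n$. The multiplicity $m''$ of the transform at any other point satisfies $m'^2+m''^2\le2n'^2$, so $m''<n'$. Starting from the free system $|-K_G|$, we see that $n$ increases strictly at each of the $r$ steps.
\end{proof}

\section{Proof of Theorem (\ref{main1}).}

For a basis $e_1,\dots,e_6$ of $V_6$, put
$$\xi_1=e_{134}-e_{125},\qquad \xi_2=e_{234}-e_{126},\qquad P=\langle\xi_1,\xi_2\rangle.$$
The plane $P$ is isotropic. Let $O\subset\Gr(2,\wedge^3V_6)$ be its $\GL(V_6)$-orbit. For a flag $V_2\subset V_4\subset V_6$, put
$$R_1=\wedge^3V_4,\qquad R_2=\wedge^2V_2\wedge V_6,\qquad R(V_2,V_4)=R_1+R_2.$$
The spaces $R_1$ and $R_2$ have dimension $4$, and all their non-zero elements are decomposable. Their sum has dimension $6$. It contains $P$ when $V_i=\langle e_1,\dots,e_i\rangle$.

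We shall establish a more precise form of Theorem (\ref{main1}).

\begin{theorem}\label{main3}
Let $A\in\LG$ contain no decomposable vector.
\begin{enumerate}
\item There is a basis of $V_6$ such that $P\subset A$ and $\dim(A\cap\wedge^3V_5)\ge2$, where $V_5=\langle e_1,\dots,e_5\rangle$.
\item For such a basis, the point $o=[e_{12}]$ lies on $X_{A,V_5}$, and $p_{35}$, $p_{45}$ span a pencil of hyperplane sections of multiplicity at least $3$ at $o$.
\item $X_{A,V_5}$ is not solid.
\item If $A$ is general, some GM threefold with Lagrangian $A$ is birational to a del Pezzo fibration of degree $2$ over $\PP^1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem31}
\begin{enumerate}
\item A two-dimensional subspace of $R(V_2,V_4)$ which meets $R_1$ and $R_2$ trivially belongs to $O$.
\item The $\GL(V_6)$-orbit of each non-zero element of $P$ has dimension $15$.
\item $\dim O=20$.
\end{enumerate}
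\end{lemma}

\begin{proof}
Choose $e_1,\dots,e_4$ adapted to the flag. A subspace as in (1) maps isomorphically onto $R(V_2,V_4)/R_2$. Hence it has a basis
$$e_{134}-e_{12}\wedge u,\qquad e_{234}-e_{12}\wedge u'.$$
Since it meets $R_1$ trivially, $u$ and $u'$ are independent modulo $V_4$. Taking $e_5=u$ and $e_6=u'$ proves (1).

We have
\begin{equation}\label{eq:st}
s\xi_1+t\xi_2=(se_1+te_2)\wedge e_{34}-e_{12}\wedge(se_5+te_6).
\end{equation}
For $(s,t)\ne(0,0)$ this has the form $v\wedge\eta$, where $v=se_1+te_2$ and $\eta\in\wedge^2(V_6/\CC v)$ has rank $4$. Such a vector determines the line $\CC v$. These vectors therefore form one orbit of dimension $5+10$, which proves (2).

The vector (\ref{eq:st}) also determines the unique hyperplane whose third exterior power contains it, namely $V_4+\CC(se_5+te_6)$. So $P$ determines the flag: $V_2$ is the span of these lines, and $V_4$ is the intersection of these hyperplanes. By (1), $O$ is fibred over the $12$-dimensional flag variety, with fibres open in $\Gr(2,6)$. Thus $\dim O=12+8$.
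\end{proof}

\begin{lemma}\label{lem32}
A general $A\in\LG$ contains a member of $O$.
\end{lemma}

\begin{proof}
Let $\LG_P$ be the variety of Lagrangians containing $P$. It is the Lagrangian Grassmannian of the $16$-dimensional space $E=P^\perp/P$, and it has dimension $36$. We show that the action map $\GL(V_6)\times\LG_P\to\LG$ has surjective differential at $(1,A)$ for general $A\in\LG_P$.

The tangent space of $\LG$ at $A$ is $\Sym^2A^*$. The tangent space of $\LG_P$ is the annihilator of $P\cdot A\subset\Sym^2A$. An element $g\in\mathfrak{gl}(V_6)$ gives the tangent vector $(a,b)\mapsto\omega(ga,b)$. Define
$$\mu:P\cdot P^\perp\to\mathfrak{gl}(V_6)^*,\qquad \mu(\xi\cdot a)(g)=\omega(g\xi,a),$$
where $P\cdot P^\perp\subset\Sym^2P^\perp$. This is well defined because $P$ is isotropic. Put $N=\ker\mu$. The differential is surjective exactly when $N\cap(P\cdot A)=0$.

The exact sequence
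$$0\to\Sym^2P\to P\cdot P^\perp\to P\otimes E\to0$$
gives $\dim(P\cdot P^\perp)=35$. The annihilator of the image of $\mu$ is $\{g\mid gP\subset P\}$. Hence $\mu$ has rank $\dim O=20$, and $\dim N=15$. An element of $N$ lies in $P\cdot A$ exactly when its image in $P\otimes E$ lies in $P\otimes(A/P)$. We distinguish three cases according to the rank of this image.

{\it Rank $0$.} The element is $\alpha\xi_1^2+\beta\xi_1\xi_2+\gamma\xi_2^2$. Let $g_{ij}$ send $e_i$ to $e_j$ and kill the other basis vectors. Then $g_{16}\xi_2=0$ and $g_{25}\xi_1=0$, while
$$\omega(g_{16}\xi_1,\xi_1),\qquad \omega(g_{25}\xi_2,\xi_2),\qquad \omega(g_{15}\xi_1,\xi_2)$$
are all non-zero. Evaluation on $g_{16}$, $g_{25}$, $g_{15}$ gives in turn $\alpha=0$, $\gamma=0$, $\beta=0$.

{\it Rank $1$.} The image is $\xi\otimes\bar a$ with $a\in P^\perp$, and $\mu(\xi\cdot a)$ lies in the three-dimensional space $\mu(\Sym^2P)$. For fixed $\xi\neq0$, the kernel of $a\mapsto\mu(\xi\cdot a)$ lies in $(\mathfrak{gl}(V_6)\xi)^\perp$. This space has dimension $5$ by Lemma (\ref{lem31})(2). So $a$ lies in a subspace of dimension at most $8$, which contains $P$. As $[\xi]$ varies in $\PP^1$, the points $[\bar a]\in\PP(E)$ therefore sweep out a set of dimension at most $1+5=6$. The Lagrangians of $E$ containing a given non-zero vector form a family of dimension $28$. Since $6+28<36$, a general $A/P$ contains no such $\bar a$.

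{\it Rank $2$.} The image determines a two-dimensional subspace of $E$. These subspaces form a family of dimension at most $\dim\PP(N)=14$. The Lagrangians of $E$ containing a given one form a family of dimension $21$, if there are any. Since $14+21<36$, a general $A/P$ contains none of them.

Thus $N\cap(P\cdot A)=0$ for general $A\in\LG_P$.
\end{proof}

\begin{lemma}\label{lem33}
Theorem (\ref{main3})(1) holds.
\end{lemma}

\begin{proof}
The set of $A\in\LG$ with $\dim(A\cap R(V_2,V_4))\ge2$ for some flag is closed, because the flag variety is complete. It is dense by Lemma (\ref{lem32}), so it is all of $\LG$. If $A$ has no decomposable vector, it meets $R_1$ and $R_2$ trivially. By Lemma (\ref{lem31})(1) we then have $P\subset A$ in a suitable basis.

Consider the line $\PP^1$ of hyperplanes $V_5=V_4+\CC(se_5+te_6)$. Let $\mathcal F$ be the bundle on it with fibres $\wedge^3V_5$. It is an extension of $\wedge^2V_4\otimes\mathcal O(-1)$ by $\wedge^3V_4\otimes\mathcal O$, so $\deg\mathcal F=-6$. By (\ref{eq:st}), the vectors $s\xi_1+t\xi_2$ span a subbundle $\mathcal O(-1)$ of both $\mathcal F$ and $A\otimes\mathcal O$.

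Suppose that $\dim(A\cap\wedge^3V_5)=1$ at every point of the line. Since $A$ and $\wedge^3V_5$ are Lagrangian, $\omega$ then gives an exact sequence
$$0\to\mathcal O(-1)\to\mathcal F\to A^*\otimes\mathcal O\to\mathcal O(1)\to0.$$
This forces $\deg\mathcal F=-2$, a contradiction. So the dimension is at least $2$ at some point $(s:t)$. Acting by the same element of ${\rm SL}_2$ on $(e_1,e_2)$ and on $(e_5,e_6)$ preserves $P$. In this way we may move that point to $(1:0)$.
\end{proof}

In the next two lemmas we fix such a basis, take $v_0=e_6$, and put $X=X_{A,V_5}$.

\begin{lemma}\label{lem34}
We have $e_{12}\in W$, and $p_{34}=p_{25}$ on $W$. Up to a non-zero factor,
$$Q=p_{12}p_{15}+Q',$$
where $Q'$ does not involve $p_{12}$. Moreover, Theorem (\ref{main3})(2) holds.
\end{lemma}

\begin{proof}
The element $\xi_1\in A\cap\wedge^3V_5$ annihilates $W$, and this is the equation $p_{34}=p_{25}$. Since $-\xi_2=-e_{234}+e_6\wedge e_{12}$ lies in $A$, we have $e_{12}\in W$. By (\ref{eq:q}), $q(e_{12},w')=e_{234}\wedge w'$, which is a fixed non-zero multiple of $p_{15}(w')$. This gives the form of $Q$. It also shows that $o\in X$, with $y=0$ in the special case.

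Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{X,o}$, and normalize $p_{12}=1$. All other coordinates lie in $\mathfrak m$. The equation $Q=0$, or $Q+y^2=0$, gives $p_{15}\in\mathfrak m^2$. Three of the Pl\"ucker relations read
$$p_{34}=p_{13}p_{24}-p_{14}p_{23},\quad p_{35}=p_{13}p_{25}-p_{15}p_{23},\quad p_{45}=p_{14}p_{25}-p_{15}p_{24}.$$
The first gives $p_{25}=p_{34}\in\mathfrak m^2$. The other two then give $p_{35},p_{45}\in\mathfrak m^3$.

Finally, $p_{35}$ and $p_{45}$ are linearly independent on $W$. Otherwise $A\cap\wedge^3V_5$ would contain a non-zero combination of $e_{124}$ and $e_{123}$, which is decomposable.
\end{proof}

\begin{lemma}\label{lem35}
$X$ is not solid.
\end{lemma}

\begin{proof}
A general member $S$ of the pencil is integral, since its class generates $\Pic X$. Its dualizing sheaf is trivial. Let $\tilde S$ be the minimal resolution of its normalization. Then $K_{\tilde S}\sim-\Delta$ with $\Delta\ge0$, and $\Delta=0$ only if $S$ is normal with Du Val singularities. A point of multiplicity at least $3$ is not Du Val. So $\Delta\ne0$, and $\tilde S$ is birationally ruled.

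Resolve the pencil to a morphism $\tilde X\to\PP^1$ with $\tilde X$ smooth. Its general fibre is uniruled. Hence the MMP over $\PP^1$ ends with a Mori fibre space whose base dominates $\PP^1$.
\end{proof}

It remains to identify the fibres when $A$ is general. Let $\mathcal A$ be the affine space of pairs $(\lambda,Q')$ consisting of a linear and a quadratic form in the eight variables
$$p_{13},\ p_{23},\ p_{14},\ p_{24},\ p_{15},\ p_{25},\ p_{35},\ p_{45}.$$
Define
$$X_{\lambda,Q'}=(p_{34}-p_{25}=\lambda=p_{12}p_{15}+Q'=0)\subset\Gr(2,V_5).$$
Let $\mathcal A^0\subset\mathcal A$ be the open set where this is a smooth threefold. By Theorem (\ref{dk})(3), its Lagrangian defines a morphism $\mathcal A^0\to\LG$. By Theorem (\ref{dk})(1) and Lemmas (\ref{lem33}), (\ref{lem34}), the induced morphism
\begin{equation}\label{eq:dom}
\GL(V_6)\times\mathcal A^0\to\LG
\end{equation}
is dominant. In particular $\mathcal A^0$ is not empty.

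\begin{lemma}\label{lem36}
For general $(\lambda,Q')$, the threefold $X_{\lambda,Q'}$ is birational to a del Pezzo fibration of degree $2$ over $\PP^1$. The fibration is given by $t=p_{45}/p_{35}$.
\end{lemma}

\begin{proof}
Let $U\subset X_{\lambda,Q'}$ be the open set $p_{35}\ne0$. A point of $\Gr(2,V_5)$ with $p_{35}\ne0$ and $p_{34}=p_{25}$ is the row space of a unique matrix
$$\begin{pmatrix}x_1&x_2&1&t&0\\ y_1&y_2&0&x_2&1\end{pmatrix}.$$
Regard $t$ as a parameter. Give weight $1$ to $x_1$, $x_2$ and to a homogenizing variable $u$, and give weight $2$ to $y_1$, $y_2$. The eight variables become the following forms of degree $2$:
\begin{equation}\label{eq:forms}
\begin{array}{llll}
p_{13}=-y_1,& p_{23}=-y_2,& p_{14}=x_1x_2-ty_1,& p_{24}=x_2^2-ty_2,\\
p_{15}=x_1u,& p_{25}=x_2u,& p_{35}=u^2,& p_{45}=tu^2.
\end{array}
\end{equation}
The product $p_{12}p_{15}$ becomes $x_1(x_1y_2-x_2y_1)$, of degree $4$. So the generic fibre of $t:U\to\mathbf A^1$ is the open subset $u\ne0$ of
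$$G=\bigl(\lambda=x_1(x_1y_2-x_2y_1)+Q'=0\bigr)\subset\PP(1,1,1,2,2)_{\CC(t)}.$$

Consider the following three conditions on $(\lambda,Q',t)\in\mathcal A\times\mathbf A^1$:
\begin{itemize}
\item the coefficient of $y_2$ in $\lambda$ is non-zero, so that eliminating $y_2$ leaves a quartic in $\PP(1,1,1,2)$;
\item this quartic misses the vertex and is smooth;
\item its section by $u=0$ is smooth.
\end{itemize}
Together they define an open set. To see that it is not empty, take $t=0$ and $\lambda=p_{14}-p_{23}$. Then $y_2=-x_1x_2$, and the quartic is
$$x_1^3x_2+x_1x_2y_1=Q''(y_1,\,x_1x_2,\,x_2^2,\,x_1u,\,x_2u,\,u^2),$$
where $Q''$ is an arbitrary quadratic form. The linear system spanned by these quartics has the single base point $x_2=u=y_1=0$. In the chart $x_1=1$, the linear part of the equation at this point is $x_2$. So the surface and its section by $u=0$ are both smooth there. By Bertini's theorem, a general $Q''$ satisfies all three conditions.

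Since $\mathcal A$ is irreducible, a general $(\lambda,Q')$ lies in $\mathcal A^0$ and satisfies the conditions for generic $t$. Then $G$ is a del Pezzo surface of degree $2$. The curve $C=(u=0)$ on it is a smooth anticanonical curve, hence irreducible.

The hyperplane class generates $\Pic X_{\lambda,Q'}$, so $\Pic U=0$. Therefore $\Pic(G\setminus C)=0$, and $\Pic G=\ZZ C$. Take a smooth projective model over $\PP^1$ with generic fibre $G$, and run the MMP over $\PP^1$. Since $G$ has Picard number one, the generic fibre does not change, and the result is a del Pezzo fibration over $\PP^1$.
\end{proof}

The morphism (\ref{eq:dom}) stays dominant when $\mathcal A^0$ is replaced by a dense open subset. So Lemma (\ref{lem36}) gives Theorem (\ref{main3})(4), and all parts of that theorem are proved. Together with Theorem (\ref{dk})(2) and (4), they yield Theorem (\ref{main1}).

\section{Proof of Theorem (\ref{main2}).}

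Let $M\to B$ be a del Pezzo fibration of degree $2$. Put $\KK=\CC(B)$, and let $G$ be the generic fibre. It has Picard number one.

Suppose that $\Sigma$ is a surface over the function field of a smooth projective complex curve $B'$. We say that the pair $(B',\Sigma)$ {\it can be defined over} an algebraically closed subfield $k\subset\CC$ if it is isomorphic over $\CC$ to the base change of such a pair over $k$. Let $\td(\Sigma)$ be the least transcendence degree over $\QQ$ of such a field $k$. It is finite, and it depends only on the isomorphism class of the pair. Define $\td$ in the same way for a complex variety, and for a birational map between Mori fibre spaces.

By Theorem (\ref{sarkisov})(4), terminal Fano threefolds correspond to points of finitely many Hilbert schemes, each of finite type over $\QQ$. So there is an integer $d_0$ such that $\td(Z)\le d_0$ for every terminal Fano threefold $Z$.

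Fix $d\ge d_0$. Let $I$ be the set of isomorphism classes of pairs $(B,\Sigma_\sigma)$, where $\sigma\in G(\KK)$ is good and $\td(\Sigma_\sigma)>d$. Let $\Gamma$ be the free product of groups $\langle s_i\rangle$ of order $2$, indexed by $i\in I$. For a good point $\sigma$, put $s(\sigma)=s_i$ if $(B,\Sigma_\sigma)$ has class $i\in I$, and put $s(\sigma)=1$ otherwise. We say that a Sarkisov link has {\it class $i$} if the base of its rank $2$ fibration is a curve, and this curve together with the generic fibre has class $i$.

\begin{theorem}\label{main4}
\begin{enumerate}
\item The set $I$ is infinite.
\item There is a homomorphism $\Phi$ to $\Gamma$ from the groupoid of birational maps between Mori fibre spaces birational to $M$, which sends links of class $i\in I$ to $s_i$, and all other links and all isomorphisms to $1$.
\item For each good point $\sigma$, the involution $\beta_\sigma\in\Bir(M)$ satisfies $\Phi(\beta_\sigma)=s(\sigma)$.
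\item If $\td(f)\le d$, then $\Phi(f)=1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem41}
The numbers $\td(\Sigma_\sigma)$, for $\sigma$ good, are unbounded. In particular $I$ is infinite.
\end{lemma}

\begin{proof}
Fix a model of $M\to B$ over an algebraically closed field $k_0\subset\CC$ of finite transcendence degree. Choose distinct points $b_1,\dots,b_r\in B(k_0)$ over which the fibration is smooth. Choose complex points $z_j\in M_{b_j}$ such that $(z_1,\dots,z_r)$ is generic over $k_0$ in $\prod_j M_{b_j}$. Its coordinates generate a field of transcendence degree $2r$ over $k_0$. By \cite{GHS03} and \cite{KMM92}, applied to a resolution of $M$, there is a section $\sigma$ through all the $z_j$. The blow-up of $M_{b_1}$ at the general point $z_1$ is a del Pezzo surface. Since ampleness is an open condition, $\sigma$ is good.

Put $e=\td(\Sigma_\sigma)$. The scheme of isomorphisms between two smooth projective curves has dimension at most $3$. Hence there is an algebraically closed field $k$ with $k_0\subset k\subset\CC$, of transcendence degree at most $e+3$ over $k_0$, such that the $\KK$-surface $\Sigma_\sigma$ comes from a surface $\Sigma_0$ over $k(B)$.

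The field $k(B)$ is algebraically closed in $\KK$. So every $\KK$-point of a finite $k(B)$-scheme is defined over $k(B)$. We apply this first to the scheme of $(-1)$-curves of $\Sigma_0$. It shows that the exceptional curve over $\sigma$ is defined over $k(B)$. Contracting it gives a pointed surface $(G_1,\sigma_1)$ over $k(B)$, which becomes isomorphic to $(G,\sigma)$ over $\KK$. The scheme of isomorphisms between two del Pezzo surfaces of degree $2$ is also finite. So this isomorphism, and with it $\sigma$, is defined over $k(B)$.

It follows that all $z_j=\sigma(b_j)$ are defined over $k$. Thus $e+3\ge2r$, and $r$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem42}
Let $\chi:M_1\dashrightarrow M_2$ be a link over $B$, where $M_1\to B$ is a del Pezzo fibration with generic fibre $G$. Let $Y\to B$ be its rank $2$ fibration, with generic fibre $Y_\KK$. Then $M_2$ is a del Pezzo fibration over $B$, and one of the following holds.
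\begin{enumerate}
\item $Y_\KK=G$, and $\chi$ is an isomorphism on generic fibres.
\item $Y_\KK=\Sigma_\tau$ for a good point $\tau$, and on generic fibres $\chi$ is $\beta_\tau$ followed by an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem (\ref{sarkisov})(3), $Y_\KK$ is a del Pezzo surface. It has a birational morphism to $G$, so it is either $G$ or some $\Sigma_\tau$. Neither surface has a morphism onto a curve. Hence the base of $M_2$ is $B$, and its generic fibre is a contraction of $Y_\KK$ of Picard number one. This settles the first case. In the second case, the maps from $Y$ to $M_1$ and to $M_2$ each contract one divisor, and these two divisors are distinct. So they induce the two different contractions of $\Sigma_\tau$.
\end{proof}

\begin{lemma}\label{lem43}
A link of class $i\in I$ is not dominated by a rank $3$ fibration over a point.
\end{lemma}

\begin{proof}
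Let $Y\to B$ be the rank $2$ fibration of the link, with generic fibre $\Sigma$. Suppose that it is dominated by a rank $3$ fibration $T$ over a point. Since $\rho(Y)\ge3=\rho(T)$, the birational contraction $T\dashrightarrow Y$ is an isomorphism in codimension one. By Theorem (\ref{sarkisov})(3), $Y$ is then isomorphic in codimension one to a terminal Fano threefold $Z$. In particular $B=\PP^1$. Choose a model of $Z$ over an algebraically closed field $k$ of transcendence degree at most $d_0$.

A resolution of $Z$ has $H^1(\mathcal O)=0$, so every Weil divisor class on $Z$ is defined over $k$. The map $Z\dashrightarrow\PP^1$ is given by a complete linear system $|F|$ of dimension one. So it is defined over $k$ for a suitable coordinate $t$ on $\PP^1$. Take for $F$ the fibre over $t=\infty$. Since $Y$ and $Z$ agree in codimension one,
$$H^0(\Sigma,-mK_\Sigma)=\Bigl(\bigcup_{l\ge0}H^0(Z,-mK_Z+lF)\Bigr)\otimes_{\CC[t]}\CC(t)$$
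for all $m\ge0$, compatibly with products. Thus the anticanonical ring of $\Sigma$ comes from $k(t)$, and so does its ${\rm Proj}$, which is $\Sigma$. This gives $\td(\Sigma)\le d_0\le d$, contrary to the definition of $I$.
\end{proof}

\begin{lemma}\label{lem44}
The homomorphism $\Phi$ exists.
\end{lemma}

\begin{proof}
The class of a link is unchanged by inversion and by composition with isomorphisms. By Theorem (\ref{sarkisov})(1) and (2), it is enough to consider an elementary relation containing a link of some class $i\in I$. Identify the base and the generic fibre of this link with $(B,\Sigma_\sigma)$.

By Lemma (\ref{lem43}), the rank $3$ fibration $T$ of the relation has base $B$. Its generic fibre is a del Pezzo surface with a birational morphism to $\Sigma_\sigma$. Since $\Sigma_\sigma$ has degree one, we get $T_\KK=\Sigma_\sigma$.

Applying Lemma (\ref{lem42}) along the cycle, we see that each Mori fibre space in the relation is a del Pezzo fibration over $B$. Its generic fibre is obtained from $T_\KK$ by one of the two extremal contractions. A link in case (1) of that lemma keeps this contraction and is sent to $1$. A link in case (2) changes the contraction and has class $i$. Around a cycle the number of changes is even. So the relation is sent to an even power of $s_i$, which is $1$.
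\end{proof}

\begin{lemma}\label{lem45}
Parts (3) and (4) of Theorem (\ref{main4}) hold.
\end{lemma}

\begin{proof}
Factor $\beta_\sigma:M\dashrightarrow M$ into links over $B$. Using Lemma (\ref{lem42}), identify the successive generic fibres with $G$. We obtain good points $\tau_1,\dots,\tau_r$ and $\alpha\in\Aut(G)$ with
$$\beta_\sigma=\alpha\circ\beta_{\tau_r}\circ\dots\circ\beta_{\tau_1},\qquad \Phi(\beta_\sigma)=s(\tau_r)\cdots s(\tau_1).$$
Then $\beta_{\tau_r}\circ\dots\circ\beta_{\tau_1}\circ\beta_\sigma$ is an automorphism. By Proposition (\ref{free}), the word $\tau_r\cdots\tau_1\sigma$ becomes empty after repeated deletion of pairs of equal adjacent letters. Therefore $s(\tau_r)\cdots s(\tau_1)s(\sigma)=1$, which proves (3).

Let $f$ be defined over an algebraically closed field $k$ of transcendence degree at most $d$. Factor it into links and isomorphisms over $k$, and extend scalars to $\CC$. All the resulting rank $2$ fibrations are defined over $k$. So none of these links has a class in $I$, and $\Phi(f)=1$.
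\end{proof}

Theorem (\ref{main4}) is now proved, and we deduce Theorem (\ref{main2}). Choose a good point $\sigma_i$ of class $i$ for each $i\in I$. Then $s_i\mapsto\beta_{\sigma_i}$ defines a section of $\Phi:\Bir(M)\to\Gamma$. Since $\Bir(X)\simeq\Bir(M)$ and $I$ is infinite, this gives (1).

For (2), we may enlarge $d$ so that $d\ge d_0$. Let $\psi:X\dashrightarrow M$ be birational. The image of $\psi^{-1}\circ\beta_{\sigma_i}\circ\psi$ under $\Phi$ is conjugate to $s_i$, so it is non-trivial. By Theorem (\ref{main4})(4), this element is not a composite of maps $f$ with $\td(f)\le d$. Finally, self-maps of bounded degree in a fixed projective embedding of $X$ are given by a bounded number of coefficients, so $\td$ is bounded on them. Hence they do not generate $\Bir(X)$.

\end{document}
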